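\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\setkomafont{sectioning}{\normalcolor\bfseries}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hf}{H_{\mathrm{f}}}
\newcommand{\Zf}{Z_{\mathrm{f}}}
\newcommand{\Zb}{Z_{\mathrm{b}}}
\newcommand{\Nb}{N_{\mathrm{b}}}
\newcommand{\Ks}{K_{\mathrm{s}}}
\newcommand{\Kr}{K_{\mathrm{r}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\re}{Re}

\title{Superfluidity in the Lee model in three dimensions}
\author{Claude}
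\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove off-diagonal long-range order, at positive temperature and in the thermodynamic limit, for the Lee model on the three-dimensional lattice. In this model two fermions on the same site can turn into a boson and back. All terms are on-site or nearest-neighbour, and the total mass is conserved. Order occurs at every temperature below the BCS critical temperature once the conversion amplitude is small. As this amplitude tends to zero, the order parameter converges to the solution of the BCS gap equation. The result holds at any filling and for arbitrarily weak effective attraction, in particular in the presence of a Fermi surface.
\end{abstract}

\section{Introduction}

We study a nonrelativistic quantum field theory at positive density. It contains two species of fermions and one species of bosons. When two fermions of different species meet they can combine into a boson, and a boson can decay into such a pair. We prove that this system is superfluid at low temperature, and that its order parameter is asymptotically the one predicted by Bardeen, Cooper and Schrieffer~\cite{BCS}.

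In the continuum this is the Galilean Lee model~\cite{LevyLeblond,Schrader}. It is a close relative of the field theory with point interactions constructed by Lampart~\cite{La19}, see also~\cite{La23}, and of systems of fermions with point interactions~\cite{MoSe17,MoSe18}. These works define Hamiltonians and bound them from below when the conserved particle numbers are fixed. Much of the physical interest lies in the next question, which is how such a theory behaves at positive density. With fermionic decay products, the Lee model is the two-channel model of a Feshbach resonance~\cite{GuRa}. On a lattice it is the boson--fermion model of superconductivity~\cite{RaRo,FrLe}. It is expected to have off-diagonal long-range order in the sense of Yang~\cite{Yang}.

To prove this, one has to show that a continuous symmetry is broken in a quantum system with short-range interactions. The classical tool is reflection positivity in space~\cite{DLS,KLS}. For superconducting fermions it has been applied at half filling, with flux $\pi$ and strong pair hopping~\cite{Koma}, but it is not available for a general Fermi sea. Mean-field theory is known to give the pressure when the interaction has infinite range~\cite{HeLi} and in the Kac limit~\cite{BPA}. Such results do not decide whether there is long-range order at a fixed finite range. The renormalisation group has been used to analyse the Goldstone boson of a superconductor in perturbation theory~\cite{FMRT}. To our knowledge, long-range pair order has not been proved for a short-range, number-conserving model with a Fermi surface and weak attraction.

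Our proof compares the quantum system with a classical model of plane rotators. We start from an expansion with nonnegative weights, which is a form of Lieb's spin reflection positivity~\cite{Lieb}. The main new observation is that the boson propagator dominates, pointwise in space and imaginary time, the covariance of a static ferromagnetic Gaussian field. Everything else in the model, including the Fermi sea, enters as a power series in this field with nonnegative coefficients. The inequalities of Ginibre~\cite{Ginibre}, Messager, Miracle-Sol\'e and Pfister~\cite{MMP} and Wells (see~\cite{BLP,DaGa}) then apply. They lead to rotators with random couplings, which we treat by the method of Garban and Spencer~\cite{GaSp}, building on~\cite{AMMSS,BPP,HaMo}. We prove the versions of these tools that we need.

We work on the lattice throughout, so the ultraviolet cutoff is not removed. This and the other limits of the result are discussed in Remark~\ref{rem:limits}.

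\section{Overview and Results}

Let $\Lambda=(\Z/L\Z)^3$, with graph Laplacian $\Delta$. The Hilbert space is the tensor product of the fermionic Fock space over $\ell^2(\Lambda)\otimes\mathbb{C}^2$ and the bosonic Fock space over $\ell^2(\Lambda)$. We write $c_{x\uparrow}$, $c_{x\downarrow}$, $b_x$ for the annihilation operators, $\Nb$ for the number of bosons, and $P_x=c_{x\downarrow}c_{x\uparrow}$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\Hf+\ud\Gamma(h)-g\sum_{x\in\Lambda}\big(b_x^*P_x+P_x^*b_x\big),
\end{equation}
where
\begin{equation*}
\Hf=\ud\Gamma(-\Delta-\mu),\qquad h=-\tfrac12\Delta+\nu,\qquad \nu=g^2/U .
\end{equation*}
Here $\mu\in\mathbb{R}$, $U>0$ and $0<g\leq1$. The operator $H$ commutes with the number of fermions plus $2\Nb$. The chemical potential $\mu$ of this conserved quantity is included in $H$, so the rest energy of a boson is $2\mu+\nu$. The interaction is infinitesimally $\Nb$-bounded, and $\ue^{-\beta H}$ is of trace class. We denote the Gibbs state by $\langle\cdot\rangle$.

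Eliminating the bosons produces an attraction between the fermions of total strength $U$ and range of order $1/g$. BCS theory replaces $gb_x$ by a number $j\geq0$. With $\xi(k)=\sum_{i=1}^3(2-2\cos k_i)-\mu$, this raises the pressure of the fermions by
\begin{equation*}
p(j)=\frac2\beta\int_{[-\pi,\pi]^3}\log\frac{\cosh\big(\frac\beta2\sqrt{\xi(k)^2+j^2}\big)}{\cosh\big(\frac\beta2\xi(k)\big)}\,\frac{\ud k}{(2\pi)^3}.
\end{equation*}
We set
\begin{equation}\label{eq:F}
F(U)=\max_{j\geq0}\big(p(j)-j^2/U\big).
\end{equation}
Since $p$ is strictly concave in $j^2$ and $0\leq p'\leq1$, there is a unique maximiser $j_*$. Hence $F$ is continuously differentiable, with $F'(U)=j_*^2/U^2\leq1/4$. We have $j_*>0$, or equivalently $F(U)>0$, exactly if
\begin{equation}\label{eq:Tc}
U\int_{[-\pi,\pi]^3}\frac{\tanh(\beta\xi(k)/2)}{2\xi(k)}\,\frac{\ud k}{(2\pi)^3}>1 .
\end{equation}
In that case $j_*$ solves the BCS gap equation, which is~\eqref{eq:Tc} with equality and with $\xi$ replaced by $(\xi^2+j_*^2)^{1/2}$. Condition~\eqref{eq:Tc} says that the temperature is below the BCS critical temperature. If $0<\mu<12$, so that there is a Fermi surface, this temperature is positive for every $U>0$.

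We now explain why the Gibbs state should be ordered. Expanding in $g$ represents $\Tr\ue^{-\beta H}$ as a gas of boson lines in space and imaginary time. The fermions only see the endpoints of the lines, and they contribute a nonnegative weight. A typical line lasts for a time $1/\nu\gg\beta$ and travels a distance of order $1/g$, so it loses almost all memory of where and when it started. We divide $\Lambda$ into boxes with sides of order $1/g$ and show that a fixed fraction of the lines can be generated by a classical field $\phi$, with one complex variable per box.

If $k$ such lines end in a box, the variable $\phi$ of that box has modulus of order at least $\sqrt k$. Under condition~\eqref{eq:Tc}, a local estimate of the free energy shows that $k$ is of order $g^{-3}$, apart from very rare boxes. The phases of $\phi$ are then at least as correlated as rotators at a temperature of order $g^3$, and these are ordered in three dimensions.

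This leads to the following theorem.

\begin{thm}\label{thm:main}
Let $\mu\in\mathbb{R}$, $U>0$ and $\beta>0$, and let $j_*$ be the maximiser in~\eqref{eq:F}. Then
\begin{equation}\label{eq:main b}
\lim_{g\to0}\,\limsup_{L\to\infty}\,\max_{x,y\in\Lambda}\big|g^2\langle b_x^*b_y\rangle-j_*^2\big|=0
\end{equation}
and
\begin{equation}\label{eq:main P}
\liminf_{g\to0}\,\liminf_{L\to\infty}\,\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\langle P_x^*P_y\rangle\geq\frac{j_*^2}{U^2}.
\end{equation}
In particular, if~\eqref{eq:Tc} holds, there is $g_0>0$ such that for every fixed $0<g<g_0$ both the bosons and the fermion pairs have off-diagonal long-range order in the thermodynamic limit.
\end{thm}

The limit $L\to\infty$ is taken first, so~\eqref{eq:main b} controls arbitrarily large distances at fixed coupling.

Section~\ref{sect:lines} sets up the line expansion and bounds its partition function. In Section~\ref{sect:field} we extract the classical field and compare it with rotators. The theorem is proved in Section~\ref{sect:proof}, and two technical lemmas are proved in the appendix.

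Throughout, $\mu$, $U$, $\beta$ are fixed. Constants $C,c>0$ may depend on them and, unless stated otherwise, on the auxiliary parameters $\kappa$, $\sigma_0$, $J$ introduced below. They never depend on $g$ or $L$.

\section{The line expansion}\label{sect:lines}

\subsection{Positivity}

We write $z=(x,t)\in\Lambda\times[0,\beta)$, and $\int\ud z$ includes the sum over $x$. Let $\tilde H$ be a matrix, or a self-adjoint operator with $\Tr\ue^{-\beta\tilde H}<\infty$. Given finite families $X,Y$ of points with distinct times $t_1<\dots<t_n$, put
\begin{equation*}
\tau_{\tilde H}(X;Y)=\Tr\,\ue^{-(\beta-t_n)\tilde H}O_n\cdots\ue^{-(t_2-t_1)\tilde H}O_1\ue^{-t_1\tilde H}.
\end{equation*}
Here $O_i=P_x^*$ if $(x,t_i)\in X$ and $O_i=P_x$ if $(x,t_i)\in Y$. Matrices satisfy $\|\ue^{O}\|\leq\|\ue^{\re O}\|$ in every Schatten norm~\cite[Thm.~IX.3.1]{Bhatia}. As $\|P_x\|=1$, H\"older's inequality gives
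\begin{equation}\label{eq:Holder}
|\tau_{\tilde H}(X;Y)|\leq\Tr\ue^{-\beta\re\tilde H}.
\end{equation}
Let $\Zf=\Tr\ue^{-\beta\Hf}$, $\Zb=\Tr\ue^{-\beta\ud\Gamma(h)}$ and $w=\tau_{\Hf}/\Zf$.

\begin{lem}\label{lem:pos}
We have $0\leq w(X;Y)\leq1$.
\end{lem}
\begin{proof}
Write the fermionic space as the tensor square of the Fock space over $\ell^2(\Lambda)$, with $c_{x\uparrow}=c_x\otimes1$ and $c_{x\downarrow}=(-1)^N\otimes c_x$. Conjugation by $(-1)^{N(N-1)/2}\otimes1$ leaves $\Hf$ unchanged and turns $P_x$ into $c_x\otimes c_x$. Every factor in $\tau_{\Hf}$ is then of the form $O\otimes O$, where $O$ is real in the occupation number basis. So $\tau_{\Hf}$ is the square of a real number. The upper bound is~\eqref{eq:Holder}.
\end{proof}

For an integrable kernel $K(z,z')\geq0$ we define
\begin{equation*}
\cZ[K](X;Y)=\sum_{r=0}^\infty\frac1{r!}\int w(X,z_1,\dots,z_r;Y,z_1',\dots,z_r')\prod_{i=1}^rK(z_i,z_i')\,\ud z_i\ud z_i',
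\end{equation*}
and $\cZ[K]=\cZ[K](\emptyset;\emptyset)$. We call a pair $(z_i,z_i')$ a \emph{line}. By Lemma~\ref{lem:pos}, the series converges and is increasing in $K$. The binomial formula gives
\begin{equation}\label{eq:binom}
\cZ[K+K']=\sum_{r=0}^\infty\frac1{r!}\int\cZ[K](z_1,\dots,z_r;z_1',\dots,z_r')\prod_{i=1}^rK'(z_i,z_i')\,\ud z_i\ud z_i' .
\end{equation}
The kernel of our model is $g^2$ times the thermal boson propagator,
\begin{equation}\label{eq:K0}
K_0(z,z')=g^2\sum_{u\in t-t'+\beta\Z,\ u>0}\ue^{-uh}(x,x').
\end{equation}
It is nonnegative, and its integral over either variable is $g^2/\nu=U$. For $\Omega\subset\Lambda$, let $H^\Omega$ be $H$ without the interaction terms at the sites of $\Omega$, and let $K_0^\Omega=K_01(x,x'\notin\Omega)$.

\begin{lem}\label{lem:Dyson}
For all $\Omega\subset\Lambda$ we have $\tau_{H^\Omega}(X;Y)=\Zf\Zb\,\cZ[K_0^\Omega](X;Y)$. For every integrable $K\geq0$,
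\begin{equation}\label{eq:Ruelle}
\cZ[K_0^\Omega+K]\leq\ue^{\|K\|_1}\cZ[K_0^\Omega].
\end{equation}
\end{lem}
\begin{proof}
The trace is an entire function of the coefficient of the interaction, with $h$ fixed, and its Taylor series is the Dyson series. The term with $r$ factors $gP^*b$ and $r$ factors $gb^*P$ has the prefactor $1/r!^2$. By Wick's theorem for the bosons, it is the integral of $\Zf\Zb\,w$ times the permanent of $(K_0^\Omega(z_i,z_l'))_{i,l}$. Since $w$ is symmetric in the $z_l'$, the $r!$ terms of the permanent contribute equally. This proves the identity. Together with~\eqref{eq:Holder} it gives $\cZ[K_0^\Omega](X;Y)\leq\cZ[K_0^\Omega]$, and~\eqref{eq:Ruelle} follows from~\eqref{eq:binom}.
\end{proof}

The pair correlation function and its average are
\begin{equation*}
\Pi(z,z')=\frac{\tau_H(z;z')}{\Tr\ue^{-\beta H}}=\frac{\cZ[K_0](z;z')}{\cZ[K_0]}\geq0,\qquad
\overline\Pi=\frac1{\beta^2|\Lambda|^2}\int\Pi(z,z')\,\ud z\ud z'.
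\end{equation*}

Given a partition of $\Lambda$ into sets $Q$, we call a kernel $\bar K$ \emph{static} if it is independent of the times and equals a constant $\bar K_{QQ'}$ on each product $Q\times Q'$. For multi-indices $n=(n_Q)$ and $m=(m_Q)$, let
\begin{equation*}
c^K(n,m)=\frac1{n!\,m!}\int\cZ[K](X;Y)\,\ud X\ud Y\geq0.
\end{equation*}
Here $X$ has $n_Q$ points and $Y$ has $m_Q$ points ranging over $Q\times[0,\beta)$, for each $Q$. For static $\bar K\geq0$, Eq.~\eqref{eq:binom} becomes
\begin{equation}\label{eq:static}
\begin{split}
\cZ[K+\bar K]&=\sum_{n,m}c^K(n,m)\per_{\bar K}(n,m),\\
\per_{\bar K}(n,m)&=n!\,m!\sum_N\prod_{Q,Q'}\frac{\bar K_{QQ'}^{N_{QQ'}}}{N_{QQ'}!}.
\end{split}
\end{equation}
The last sum runs over matrices of nonnegative integers with row sums $n$ and column sums $m$. Equivalently, $\per_{\bar K}(n,m)$ is the sum, over all bijections from $X$ to $Y$, of the product of the values of $\bar K$.

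\subsection{Bounds on the partition function}

Let $\kappa\geq1$, $\ell=\lceil\kappa/g\rceil$ and $L\geq10\ell^2$. We divide each side of $\Lambda$ into $M=\lfloor L/\ell\rfloor$ intervals of length $\ell$ or $\ell+1$. This partitions $\Lambda$ into \emph{boxes} $A$, labelled by $\V=(\Z/M\Z)^3$. Subdividing the intervals, we partition the boxes into \emph{cells} $Q$, with sides between $\ell'=\lceil g^{-1/2}\rceil$ and $2\ell'$.

Deleting the hopping terms of the fermions along one bond changes $\Hf$ by an operator of norm at most two. It therefore changes the logarithm of any partition function by at most $2\beta$. We call this \emph{cutting} the bond. For a rectangular set $A$ with sides at least $l$, let $\Hf^A$ be the part of $\Hf$ that lives in $A$. Then
\begin{equation}\label{eq:box}
\log\frac{\Tr\ue^{-\beta(\Hf^A-j\sum_{x\in A}(P_x+P_x^*))}}{\Tr\ue^{-\beta\Hf^A}}=\beta|A|\big(p(j)+O(1/l)\big),
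\end{equation}
uniformly in $j\geq0$. Indeed, closing $A$ into a torus adds $O(|A|/l)$ bonds. On the torus, the left side is $\beta|A|$ times a Riemann sum for $p(j)$, whose integrand has a $k$-gradient bounded uniformly in $j$.

Our first bound is local. The interaction in any union of boxes lowers the free energy by almost the BCS amount, whatever happens outside.

\begin{prop}\label{prop:lower}
There is a constant $C_0$, independent of $\kappa$, such that for every union of boxes $\Omega$
\begin{equation*}
\log\cZ[K_0]-\log\cZ[K_0^\Omega]\geq\beta|\Omega|\big(F(U)-C_0/\kappa\big).
\end{equation*}
\end{prop}
\begin{proof}
For a box $A$, let $h_A$ be the compression of $h$ to $\ell^2(A)$, and let $K_A$ be the kernel~\eqref{eq:K0} with $h_A$ in place of $h$. We have $0\leq\ue^{-uh_A}\leq\ue^{-uh}$ entrywise, so
\begin{equation*}
\cZ[K_0]\geq\cZ\Big[K_0^\Omega+\sum_{A\subset\Omega}K_A\Big].
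\end{equation*}
As in Lemma~\ref{lem:Dyson}, the right side is a normalised partition function. Its Hamiltonian is $H^\Omega$ with an additional, independent boson field in each $A\subset\Omega$, which has energy $h_A$ and is coupled as in~\eqref{eq:H}.

In this Hamiltonian and in $H^\Omega$, cut all bonds leaving the boxes $A\subset\Omega$. The error is $O(|\Omega|/\ell)$. Both traces now factorise, with the same factor for the original bosons and the fermions outside $\Omega$. It remains to bound from below, for each box,
\begin{equation*}
R_A=\frac{\Tr\exp\big(-\beta\big(\Hf^A+\ud\Gamma(h_A)-g\sum_{x\in A}(b_x^*P_x+P_x^*b_x)\big)\big)}{\Tr\ue^{-\beta\Hf^A}\,\Tr\ue^{-\beta\ud\Gamma(h_A)}}.
\end{equation*}
Let $\chi(x)=\min\{1,g\operatorname{dist}(x,\Lambda\setminus A)\}$ and shift $b_x\mapsto b_x+j_*\chi(x)/g$. The Hamiltonian becomes
\begin{equation*}
\Hf^A-j_*\sum_{x\in A}\chi(x)(P_x+P_x^*)+\ud\Gamma(h_A)+\frac{j_*^2}{g^2}\langle\chi,h_A\chi\rangle,
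\end{equation*}
plus terms linear in $b$ or $b^*$. The latter have zero expectation in the Gibbs state of the displayed operator. By the Peierls--Bogoliubov inequality, we may drop them for a lower bound.

The function $\chi$ differs from one on $O(|A|/\kappa)$ sites of $A$, and its gradient is at most $g$. Hence $g^{-2}\langle\chi,h_A\chi\rangle\leq|A|(1/U+O(1/\kappa))$. With~\eqref{eq:box} we obtain $\log R_A\geq\beta|A|(p(j_*)-j_*^2/U-O(1/\kappa))$.
\end{proof}

The matching upper bound is global. It allows for static changes of the kernel.

\begin{prop}\label{prop:upper}
Let $K=K_0+K'\geq0$, where $K'$ is real, symmetric and static for the partition into cells. Assume that $U_x=\int K((x,t),z')\,\ud z'$ lies in $(0,U]$ for all $x$. Then
\begin{equation*}
\log\cZ[K]\leq\beta\sum_{x\in\Lambda}F(U_x)+Cg^{1/2}|\Lambda|,
\end{equation*}
where $C$ depends only on $\mu,U,\beta$.
\end{prop}
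\begin{proof}
Let $\bar K$ be the static kernel obtained by averaging $K$ over both times and over products of cells, and let $K''=|K-\bar K|$. Then $\cZ[K]\leq\cZ[K''+\bar K]$. By Lemma~\ref{lem:kernel}(a), $\|K''\|_1\leq Cg^{1/2}|\Lambda|$.

Put $v_Q=\beta|Q|$, and let $U_Q$ be the value of $U_x$ on $Q$. Then
\begin{equation*}
\sum_{Q'}\bar K_{QQ'}v_{Q'}=\sum_{Q'}\bar K_{Q'Q}v_{Q'}=U_Q .
\end{equation*}
Multiply the sum over $N$ in~\eqref{eq:static} by $\prod_Qv_Q^{m_Q}$ and drop the condition on the column sums. By the multinomial theorem, the result is at most $\prod_QU_Q^{n_Q}/n_Q!$. The same holds with $n$ and $m$ exchanged. The geometric mean of the two bounds is
\begin{equation*}
\per_{\bar K}(n,m)\leq\prod_Q\sqrt{n_Q!\,m_Q!}\,(U_Q/v_Q)^{(n_Q+m_Q)/2}.
\end{equation*}
Let $r_Q,r_Q'$ be independent random variables with density $r\ue^{-r^2/2}$ on $(0,\infty)$. Their moments of order $k$ are at least $k!!\geq\sqrt{k!}$. With $j_Q=(U_Q/v_Q)^{1/2}r_Q$ and $j_Q'=(U_Q/v_Q)^{1/2}r_Q'$, it follows that
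\begin{equation*}
\cZ[K]\leq\E\sum_{n,m}c^{K''}(n,m)\,j^n(j')^m .
\end{equation*}
The sum over $n,m$ is a Dyson series. It equals $\cZ[K'']$ with $w$ replaced by $\tau_{\tilde H}/\Zf$, where
\begin{equation*}
\tilde H=\Hf-\sum_Q\sum_{x\in Q}(j_QP_x^*+j_Q'P_x).
\end{equation*}
We apply~\eqref{eq:Holder}, cut all bonds between cells, and use~\eqref{eq:box}. With $s_Q=(j_Q+j_Q')/2$, this gives
\begin{equation*}
\cZ[K]\leq\ue^{Cg^{1/2}|\Lambda|}\prod_Q\E\,\ue^{v_Qp(s_Q)}.
\end{equation*}
For $\eps=1/\ell'$, the definition of $F$ yields
\begin{equation*}
v_Qp(s_Q)\leq v_QF((1+\eps)U_Q)+\frac{r_Q^2+r_Q'^2}{2(1+\eps)}.
\end{equation*}
Since $F'\leq1/4$, we get $\E\,\ue^{v_Qp(s_Q)}\leq(1+\ell')^2\exp(v_QF(U_Q)+v_QU/(4\ell'))$. There are at most $|\Lambda|/\ell'^3$ cells, so the claim follows.
\end{proof}

Take $K'=0$ in Proposition~\ref{prop:upper}, and $\Omega=\Lambda$, $\kappa=g^{-1/2}$ in Proposition~\ref{prop:lower}. For all sufficiently large $L$, depending on $g$, we find
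\begin{equation}\label{eq:pressure}
\big|\log\cZ[K_0]-\beta|\Lambda|F(U)\big|\leq Cg^{1/2}|\Lambda|.
\end{equation}

\section{The classical field}\label{sect:field}

In this section we assume~\eqref{eq:Tc}. We fix $\kappa\geq1$ such that $C_0/\kappa\leq F(U)/2$, and take $g$ so small that $\ell^2\geq\beta$.

\subsection{The static part of the propagator}

We call two boxes adjacent if their labels have distance one or two in the maximum norm on $\V$. Let $\mathsf T$ be the adjacency matrix of this graph, which has degree $124$. For $0<J\leq10^{-3}$ and $\sigma_0>0$ we set
\begin{equation*}
G=(1-J\mathsf T)^{-1},\qquad\sigma=\sigma_0\ell^{-3},\qquad\Ks(z,z')=\sigma\,G(A(z),A(z')),
\end{equation*}
where $A(z)$ is the box containing the spatial component of $z$.

\begin{lem}\label{lem:dom}
There is $c_0>0$, independent of $g$ and $L$, such that $\Ks\leq K_0$ pointwise if $\sigma_0,J\leq c_0$.
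\end{lem}
\begin{proof}
We have $\nu\ell^2\leq4\kappa^2/U$. By the heat kernel bound~\eqref{eq:heat low}, there is $c_1>0$ such that $\ue^{-uh}(x,x')\geq c_1\ell^{-3}$ for $\ell^2\leq u\leq2\ell^2$ and $x,x'$ in equal or adjacent boxes $A,A'$. Now let $u\in[(n+1)\ell^2,(n+2)\ell^2)$ with $n\geq0$, and let $x\in A$, $x'\in A'$ be arbitrary. Split $u$ into $n+1$ equal parts. Each box has at least $\ell^3$ sites, so the semigroup property gives
\begin{equation*}
\ue^{-uh}(x,x')\geq c_1^{n+1}\ell^{-3}(1+\mathsf T)^{n+1}(A,A')\geq c_1\ell^{-3}(c_1\mathsf T)^n(A,A').
\end{equation*}
Each of these intervals contains at least $\ell^2/(2\beta)$ of the values of $u$ in~\eqref{eq:K0}. As $g^2\ell^2\geq1$, we obtain $K_0\geq\frac{c_1}{2\beta}\ell^{-3}\sum_n(c_1\mathsf T)^n(A,A')$.
\end{proof}

We fix such $\sigma_0$ and $J$, and write $K_0=\Ks+\Kr$ with $\Kr\geq0$. The series for $\cZ[\Ks+\Kr]$, divided by its sum, defines a probability measure $\mathbb P$ on finite configurations of lines. Each line carries either $\Ks$ or $\Kr$, and we call the former \emph{static}. Let $n_A$ and $m_A$ count the static lines $(z,z')$ with $A(z)=A$ and $A(z')=A$, respectively. Put
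\begin{equation*}
k_A=n_A+m_A,\qquad k_S=\sum_{A\in S}k_A\quad(S\subset\V).
\end{equation*}

Let $\mathfrak m$ be the Gaussian probability measure on $\mathbb C^\V$ with density proportional to $\exp(-\langle\phi,(1-J\mathsf T)\phi\rangle)$. By~\eqref{eq:static} and Wick's theorem,
\begin{equation}\label{eq:law}
\mathbb P(n,m)=\frac{c^{\Kr}(n,m)\,\sigma^{|n|}}{\cZ[K_0]}\int\phi^n\bar\phi^m\,\ud\mathfrak m .
\end{equation}
The two-point function of the classical field is
\begin{equation}\label{eq:Sigma}
\Sigma(B,B')=\sum_{n,m}\frac{c^{\Kr}(n,m)\,\sigma^{|n|}}{\cZ[K_0]}\int\phi_B\bar\phi_{B'}\,\phi^n\bar\phi^m\,\ud\mathfrak m,\qquad B,B'\in\V.
\end{equation}
All terms of this sum are nonnegative. In Wick's theorem, either $\phi_B$ is contracted with $\bar\phi_{B'}$, or each of them is contracted with one of the other factors. Summing the remaining contractions as in~\eqref{eq:static} gives
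\begin{equation}\label{eq:Sigma Pi}
\Sigma(B,B')=G(B,B')+\sigma\int G(B,A(z'))\,G(A(z),B')\,\Pi(z,z')\,\ud z\ud z'.
\end{equation}

\subsection{The number of static lines}

We need two estimates on $k_A$. The first holds for every set of boxes, however small, and will give long-range order.

\begin{prop}\label{prop:Peierls}
There is $c>0$ such that $\E\,\ue^{-k_S}\leq\ue^{-c\ell^3|S|}$ for all $S\subset\V$.
\end{prop}
\begin{proof}
Choose $\eta\in(0,1/2)$ with $2\eta(1+U)\leq F(U)/4$. By Lemma~\ref{lem:kernel}(b) there is $R\geq1$ such that, with $K_1=\min\{K_0,R\Ks\}$, the integral of $K_0-K_1$ over either variable is at most $\eta$. We refine $\mathbb P$ according to
\begin{equation*}
K_0=\Ks+(K_1-\Ks)+(K_0-K_1),
\end{equation*}
and call lines of the first two kinds \emph{eligible}.

Let $\Omega$ be the union of the boxes in $S$. Let $\mathcal L$ be the set of lines with at least one endpoint over $\Omega$, and let $q$ be the number of eligible lines in $\mathcal L$. By~\eqref{eq:Ruelle} and Proposition~\ref{prop:lower},
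\begin{align*}
\E\,\eta^q&=\frac{\cZ\big[K_0^\Omega+(K_0-K_1+\eta K_1)1_{\mathcal L}\big]}{\cZ[K_0]}\\
&\leq\ue^{2\beta|\Omega|\eta(1+U)}\,\ue^{-\beta|\Omega|F(U)/2}\leq\ue^{-\beta|\Omega|F(U)/4}.
\end{align*}
Condition on the lines and on which of them are eligible. The eligible lines are then static independently, each with probability $\Ks/K_1\geq1/R$. Every static line in $\mathcal L$ contributes to $k_S$. Define $\alpha\in(0,1)$ by $\eta^\alpha=1-1/(2R)$. Then
\begin{equation*}
\E\,\ue^{-k_S}\leq\E\,(1-1/(2R))^q\leq(\E\,\eta^q)^\alpha
\end{equation*}
by Jensen's inequality, and $|\Omega|\geq\ell^3|S|$.
\end{proof}

The second estimate concerns most boxes only, but it has the correct constant. Put
\begin{equation*}
\bar k=2\sigma\beta^2\ell^6F'(U),
\end{equation*}
which is a fixed positive multiple of $\ell^3$.

\begin{prop}\label{prop:typical}
Let $0<\eps<1$ and let $g$ be sufficiently small. With probability tending to one as $L\to\infty$, at least $(1-\eps)|\V|$ boxes satisfy $k_A>(1-\eps)\bar k$.
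\end{prop}
\begin{proof}
For $S\subset\V$ and $0<s<1$, set $d(z)=1-s1(A(z)\in S)$. Then
\begin{equation*}
\E\,(1-s)^{k_S}=\cZ[K]/\cZ[K_0],\qquad K(z,z')=\Kr(z,z')+d(z)d(z')\Ks(z,z').
\end{equation*}
This kernel satisfies the hypotheses of Proposition~\ref{prop:upper}. Since $G(A,A)\geq1$, we have $U_x\leq U-(2s-s^2)\sigma_0\beta$ on the boxes in $S$. With~\eqref{eq:pressure},
\begin{equation*}
\log\E\,(1-s)^{k_S}\leq-|S|\,\bar k\,(s+o(s))+Cg^{1/2}|\Lambda|,
\end{equation*}
where $o(s)$ refers to $s\to0$ and is uniform in $g,L,S$. Fix a small $s$, depending on $\eps$. Markov's inequality gives
\begin{equation*}
\mathbb P\big(k_A\leq(1-\eps)\bar k\text{ for all }A\in S\big)\leq\exp\big(-\tfrac12\eps s\bar k|S|+Cg^{1/2}|\Lambda|\big).
\end{equation*}
There are at most $2^{|\V|}$ sets with $|S|\geq\eps|\V|$, and $|\Lambda|\leq8\ell^3|\V|$. For small $g$, the sum of these probabilities is therefore at most $\ue^{-|\V|}$.
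\end{proof}

\subsection{Comparison with rotators}

Fix $n,m$ and set $\rho_A=\sqrt{(k_A+1)/2}$. Orient the edges of the graph in any way. For an edge $e=(A,A')$, write $J_e=2J\rho_A\rho_{A'}$ and $\vartheta_e=\vartheta_A-\vartheta_{A'}$. Given angles $\omega=(\omega_e)$, let $\langle\cdot\rangle_\omega$ be the expectation on $(\mathbb R/2\pi\Z)^\V$ with density proportional to
\begin{equation*}
\exp\Big(\sum_eJ_e\cos(\vartheta_e-\omega_e)\Big).
\end{equation*}
The next lemma combines the inequalities of Ginibre, Messager--Miracle-Sol\'e--Pfister and Wells.

\begin{lem}\label{lem:Ginibre}
For $B\neq B'$ and all $\omega$,
\begin{equation*}
\int\re(\phi_B\bar\phi_{B'})\,\phi^n\bar\phi^m\,\ud\mathfrak m\geq\rho_B\rho_{B'}\big|\langle\ue^{\ui(\vartheta_B-\vartheta_{B'})}\rangle_\omega\big|\int\phi^n\bar\phi^m\,\ud\mathfrak m .
\end{equation*}
\end{lem}
\begin{proof}
Write $\phi_A=r_A\ue^{\ui\theta_A}$ and $\varrho_A(r)=r^{k_A+1}\ue^{-r^2}$. By the symmetry $\theta\mapsto-\theta$, the phase of $\phi^n\bar\phi^m$ may be replaced by $\cos((n-m)\cdot\theta)$. It suffices to show, for every $\alpha\in\mathbb R$, that the function
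\begin{multline}\label{eq:duplicate}
\cos((n-m)\cdot\theta)\,\big[r_Br_{B'}\cos(\theta_B-\theta_{B'})-\rho_B\rho_{B'}\cos(\vartheta_B-\vartheta_{B'}-\alpha)\big]\\
\times\exp\Big(2J\sum_{e=(A,A')}\big[r_Ar_{A'}\cos\theta_e+\rho_A\rho_{A'}\cos(\vartheta_e-\omega_e)\big]\Big)
\end{multline}
has a nonnegative integral with respect to $\prod_A\varrho_A(r_A)\,\ud r_A\ud\theta_A\ud\vartheta_A$.

Substitute $\theta=u-v$ and $\vartheta=u+v$. This is a surjective homomorphism of tori, so it preserves the normalised Haar measure. For an integer vector $q$ and a real number $\alpha$, put $s(u)=q\cdot u-\alpha/2$. For all real $a,a'$,
\begin{multline*}
a\cos(q\cdot\theta)\pm a'\cos(q\cdot\vartheta-\alpha)\\
=(a\pm a')\cos s(u)\cos s(v)+(a\mp a')\sin s(u)\sin s(v).
\end{multline*}
We apply this to the first cosine and to all square brackets in~\eqref{eq:duplicate}. We also use
\begin{equation*}
rr'\pm\rho\rho'=\tfrac12\big[(r+\rho)(r'\pm\rho')+(r-\rho)(r'\mp\rho')\big]
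\end{equation*}
and expand the exponential. The expansion is dominated by a polynomial times $\exp(248J\sum_A(r_A+\rho_A)^2)$, which is integrable. So the integral is a sum, with nonnegative coefficients, of terms
\begin{equation*}
\Big(\int\Phi(u)\,\ud u\Big)^2\prod_A\int_0^\infty(r+\rho_A)^{i_A}(r-\rho_A)^{l_A}\varrho_A(r)\,\ud r
\end{equation*}
with real functions $\Phi$ and integers $i_A,l_A\geq0$. For $0<y<\rho_A$ we have
\begin{equation*}
\log\frac{\varrho_A(\rho_A+y)}{\varrho_A(\rho_A-y)}\geq(k_A+1)\frac{2y}{\rho_A}-4\rho_Ay=0 .
\end{equation*}
Pairing the points $\rho_A\pm y$ shows that each radial integral is nonnegative, also for odd $l_A$.
\end{proof}

We are free to choose $\omega$. Following~\cite{GaSp}, we choose it at random on the Nishimori line.

\begin{prop}\label{prop:rotators}
For $B\neq B'$ there is a function $D_{BB'}\geq1$ of $(k_A)_{A\in\V}$ such that
\begin{equation*}
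\sup_\omega\big|\langle\ue^{\ui(\vartheta_B-\vartheta_{B'})}\rangle_\omega\big|\geq D_{BB'}^{-1/2}.
\end{equation*}
For small $g$ it satisfies $\E D_{BB'}\leq1+C\ell^{-3}$, uniformly in $B$, $B'$ and $L$.
\end{prop}
\begin{proof}
Fix $(k_A)$. Let $\Theta_A$ be uniform angles and let $\zeta_e$ have density proportional to $\ue^{J_e\cos\zeta}$, all independent. We denote their expectation by $\mathbf E$, and put $\lambda_e=\mathbf E\,\ue^{\ui\zeta_e}\in(0,1)$ and $\omega_e=\Theta_e+\zeta_e$. By Bayes' formula, the conditional law of $\Theta$ given $\omega$ is $\langle\cdot\rangle_\omega$.

Let $\gamma$ be the random path from $B$ to $B'$ of Lemma~\ref{lem:paths}, and let $\mathbf E_\gamma$ be the average over $\gamma$. Define
\begin{equation*}
W=\mathbf E_\gamma\prod_{e\in\gamma}\lambda_e^{-1}\ue^{\pm\ui\omega_e},
\end{equation*}
with the sign given by the direction in which $\gamma$ traverses $e$. Then $\mathbf E[W\,|\,\Theta]=\ue^{\ui(\Theta_B-\Theta_{B'})}$. Two copies of the path traverse their common edges in the same direction, so
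\begin{equation*}
D_{BB'}:=\mathbf E|W|^2=\mathbf E_\gamma\mathbf E_{\gamma'}\prod_{e\in\gamma\cap\gamma'}\lambda_e^{-2}.
\end{equation*}
The first claim now follows from the Cauchy--Schwarz inequality and
\begin{equation*}
1=\mathbf E\big[\overline W\ue^{\ui(\Theta_B-\Theta_{B'})}\big]=\mathbf E\big[\overline W\langle\ue^{\ui(\vartheta_B-\vartheta_{B'})}\rangle_\omega\big].
\end{equation*}

As a function of $J_e$, we have $\lambda_e\sim J_e/2$ at zero and $1-\lambda_e\sim1/(2J_e)$ at infinity. Hence
\begin{equation*}
\lambda_e^{-1}\leq1+\frac C{J_e}\leq\Big(1+\frac{C'}{k_A+1}\Big)\Big(1+\frac{C'}{k_{A'}+1}\Big).
\end{equation*}
Let $S$ be the set of boxes visited by both paths. Each of them belongs to at most two common edges, so
\begin{equation*}
\prod_{e\in\gamma\cap\gamma'}\lambda_e^{-2}\leq\prod_{A\in S}\Big(1+\frac C{k_A+1}\Big).
\end{equation*}
With $c$ from Proposition~\ref{prop:Peierls}, we have $(k+1)^{-1}\leq2/(c\ell^3)+\ue^{c\ell^3/2-k}$ for all $k\geq0$. Insert this, expand the product, and apply that proposition to each subset of $S$. We obtain
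\begin{equation*}
\E\prod_{A\in S}\Big(1+\frac C{k_A+1}\Big)\leq\Big(1+\frac{2C}{c\ell^3}+C\ue^{-c\ell^3/2}\Big)^{|S|}.
\end{equation*}
The law of the paths does not depend on $(k_A)$, so Lemma~\ref{lem:paths} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

We first bound the averaged pair correlation from below, and then the density of bosons from above.

\begin{lem}\label{lem:Pi}
We have $\liminf_{g\to0}\liminf_{L\to\infty}\overline\Pi\geq j_*^2/U^2$.
\end{lem}
\begin{proof}
Since $\Pi\geq0$, we may assume~\eqref{eq:Tc}. Insert Lemma~\ref{lem:Ginibre} and Proposition~\ref{prop:rotators} into~\eqref{eq:Sigma}, and use~\eqref{eq:law}. For $B\neq B'$ this gives
\begin{equation*}
\tfrac12\big(\Sigma(B,B')+\Sigma(B',B)\big)\geq\E\big[\rho_B\rho_{B'}D_{BB'}^{-1/2}\big].
\end{equation*}
Let $0<\eps<1$ and call $A$ good if $k_A>(1-\eps)\bar k$. As $1-D^{-1/2}\leq D-1$ for $D\geq1$, the right side is at least
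\begin{equation*}
\tfrac12(1-\eps)\bar k\,\big(\mathbb P(B\text{ and }B'\text{ are good})-C\ell^{-3}\big).
\end{equation*}
We average over $B,B'$ and use $\Sigma(B,B)\geq0$. For small $g$, Proposition~\ref{prop:typical} yields
\begin{equation*}
\liminf_{L\to\infty}\frac1{|\V|^2}\sum_{B,B'}\Sigma(B,B')\geq(1-\eps)\,\sigma\beta^2\ell^6F'(U)\big((1-\eps)^2-C\ell^{-3}\big).
\end{equation*}
The row sums of $G$ equal $\hat G=(1-124J)^{-1}$, and $|\Lambda|\leq(\ell+1)^3|\V|$. So~\eqref{eq:Sigma Pi} gives
\begin{equation*}
\frac1{|\V|^2}\sum_{B,B'}\Sigma(B,B')\leq\frac{\hat G}{|\V|}+\sigma\hat G^2\beta^2(\ell+1)^6\,\overline\Pi .
\end{equation*}
Letting $L\to\infty$, $g\to0$ and $\eps\to0$, in this order, we find
\begin{equation*}
\liminf_{g\to0}\liminf_{L\to\infty}\overline\Pi\geq(1-124J)^2F'(U).
\end{equation*}
The left side does not depend on $J$, which may be taken arbitrarily small.
\end{proof}

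\begin{lem}\label{lem:density}
We have $\limsup_{g\to0}\limsup_{L\to\infty}g^2\langle\Nb\rangle/|\Lambda|\leq j_*^2$.
\end{lem}
\begin{proof}
Let $U'>U$, and mark by a prime all quantities defined with $\nu'=g^2/U'$. The functions $\log\Tr\ue^{-\beta H}$ and $\log\Zb$ are convex in $\nu$. Hence
\begin{align*}
\beta(\nu-\nu')\langle\Nb\rangle&\leq\log\Tr\ue^{-\beta H'}-\log\Tr\ue^{-\beta H}\\
&\leq\log\cZ[K_0']-\log\cZ[K_0]+\beta(\nu-\nu')\Tr(\ue^{\beta h'}-1)^{-1}.
\end{align*}
As $L\to\infty$, the last trace divided by $|\Lambda|$ converges to a limit that is bounded by the critical density of the ideal Bose gas. This density is finite in three dimensions. By~\eqref{eq:pressure}, applied to $U$ and to $U'$, the quantity in the lemma is at most
\begin{equation*}
\frac{F(U')-F(U)}{1/U-1/U'}.
\end{equation*}
This tends to $U^2F'(U)=j_*^2$ as $U'\to U$.
\end{proof}

We can now prove~\eqref{eq:main b}. Expand $\langle b_x^*b_y\rangle$ as in Lemma~\ref{lem:Dyson}. The two additional operators are contracted either with each other, which gives a nonnegative term, or with two vertices. Thus
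\begin{equation*}
g^2\langle b_x^*b_y\rangle\geq\int K_0(z,(x,0))\,K_0((y,0),z')\,\Pi(z,z')\,\ud z\ud z'.
\end{equation*}
The sum of $K_0$ over one spatial variable is at least $\ue^{-\beta\nu}U/\beta$. So the condensate density $n_0=|\Lambda|^{-2}\sum_{x,y}\langle b_x^*b_y\rangle$ satisfies
\begin{equation*}
g^2n_0\geq\ue^{-2\beta\nu}U^2\,\overline\Pi .
\end{equation*}
By translation invariance, $\langle b_x^*b_y\rangle$ is a Fourier series in $x-y$ with nonnegative coefficients. Its constant term is $n_0$, and the coefficients sum to $\langle\Nb\rangle/|\Lambda|$. Therefore
\begin{equation*}
|\langle b_x^*b_y\rangle-n_0|\leq\langle\Nb\rangle/|\Lambda|-n_0 .
\end{equation*}
By Lemmas~\ref{lem:Pi} and~\ref{lem:density}, both $g^2n_0$ and $g^2\langle\Nb\rangle/|\Lambda|$ converge to $j_*^2$ in the iterated limit. This proves~\eqref{eq:main b}.

For~\eqref{eq:main P}, let $P=\sum_xP_x$. Then $|\Lambda|^2\overline\Pi$ is the average over $t\in[0,\beta]$ of
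\begin{equation*}
\Tr\big(\ue^{-(\beta-t)H}P^*\ue^{-tH}P\big)\big/\Tr\ue^{-\beta H}.
\end{equation*}
This function is convex in $t$, with boundary values $\langle P^*P\rangle$ and $\langle PP^*\rangle$. Since $\|[P,P^*]\|\leq|\Lambda|$, we get $\langle P^*P\rangle\geq|\Lambda|^2\overline\Pi-|\Lambda|$. Lemma~\ref{lem:Pi} now gives~\eqref{eq:main P}. \qed

\begin{rem}\label{rem:limits}
The theorem has the following limits.
\begin{itemize}
\item In the ordered regime the density of bosons is of order $g^{-2}$, while that of the fermions is bounded. We do not treat the limit $g\to0$ at fixed total density.
\item The threshold $g_0$ depends on $\beta$, so we make no statement about the ground state.
\item If~\eqref{eq:Tc} fails, then~\eqref{eq:main b} shows that the order parameter is $o(g^{-2})$. It does not show that it vanishes at fixed $g$.
\item The threshold $g_0$ also depends on the lattice spacing. In the continuum limit at fixed coupling, the bare rest energy of the bosons diverges, as in the renormalisation procedure described in~\cite{La19}. The lifetime of a line then tends to zero, and Lemma~\ref{lem:dom} fails. Superfluidity of the model without cutoff remains open.
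\end{itemize}
\end{rem}

\appendix
\section{Technical Lemmas}

Let $q_u(x)=\ue^{u\Delta/2}(x,0)$. We use the following standard estimates for the simple random walk. They follow from the local central limit theorem on $\Z^3$, see~\cite[Ch.~2]{LaLi}, by periodisation. For $\ell\geq1$,
\begin{equation}\label{eq:heat low}
q_u(x)\geq c\ell^{-3}\qquad\text{if }\ell^2\leq u\leq2\ell^2\text{ and }|x|_\infty\leq6\ell .
\end{equation}
For $u>0$ and unit vectors $e$,
\begin{equation}\label{eq:heat up}
q_u\leq C(u^{-3/2}+L^{-3}),\quad\sum_x|x|^2q_u(x)\leq3u,\quad\|q_u(\cdot+e)-q_u\|_1\leq Cu^{-1/2}.
\end{equation}

\begin{lem}\label{lem:kernel}
\textup{(a)} Let $\bar K_0$ be the average of $K_0$ over both times and over products of cells. Then $\|K_0-\bar K_0\|_1\leq Cg^{1/2}|\Lambda|$, with $C$ depending only on $U$ and $\beta$.

\textup{(b)} For every $\eta>0$ there is $R\geq1$, independent of $g$ and $L$, such that the integral of $(K_0-R\Ks)_+$ over either variable is at most $\eta$.
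\end{lem}
\begin{proof}
(a) The kernel $K_0$ is a function of $z-z'$, namely the periodisation in time of $g^2\Phi$, where $\Phi(x,u)=1(u>0)\ue^{-\nu u}q_u(x)$. Averaging over a cell is dominated by a constant times averaging over shifts of length $O(\ell')$. Hence
\begin{equation*}
\|K_0-\bar K_0\|_1\leq C|\Lambda|\,g^2\sup_{|y|_\infty\leq4\ell',\,|s|\leq\beta}\|\Phi(\cdot+y,\cdot+s)-\Phi\|_1 .
\end{equation*}
By~\eqref{eq:heat up}, the spatial shift contributes at most $C\ell'\nu^{-1/2}$ to the norm. The same estimate gives $\|\Delta q_u\|_1\leq Cu^{-1/2}$. The total variation of $\Phi$ in $u$ is thus at most $2+C\nu^{-1/2}$, which bounds the contribution of the shift in time. The claim follows from $g^2\ell'\nu^{-1/2}\leq Cg^{1/2}$.

(b) Let $0<\delta<1$. The terms of~\eqref{eq:K0} with $u<\delta\ell^2$ have integral at most $g^2\delta\ell^2\leq4\kappa^2\delta$. By Chebyshev's inequality, the part with $|x-x'|_\infty>\ell/\delta$ has integral at most $3\delta^2g^2/(\nu\ell)^2\leq3\delta^2U^2$. Choose $\delta$ such that the sum of these two bounds is at most $\eta$.

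By~\eqref{eq:heat up}, the remaining part of $K_0$ is bounded pointwise by
\begin{equation*}
C\delta^{-3/2}\ell^{-3}\frac{g^2}{1-\ue^{-\beta\nu}}\leq C'\delta^{-3/2}\ell^{-3}.
\end{equation*}
On its support, the two boxes are joined by at most $1/\delta+2$ edges, so $\Ks\geq\sigma_0J^{1/\delta+2}\ell^{-3}$. For large $R$, this part is therefore at most $R\Ks$.
\end{proof}

The last lemma is a version, with both endpoints fixed, of the unpredictable paths of~\cite{BPP,HaMo}. It requires at least three dimensions.

\begin{lem}\label{lem:paths}
There are universal constants $C,\eps_0>0$ with the following property. For $B\neq B'$ in $\V$ there is a random self-avoiding path from $B$ to $B'$, through adjacent boxes, such that two independent copies traverse common edges in the same direction. The number $I$ of boxes visited by both copies satisfies
\begin{equation*}
\mathbf E(1+\eps)^I\leq1+C\eps\qquad(0\leq\eps\leq\eps_0).
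\end{equation*}
\end{lem}
\begin{proof}
By symmetry we may assume $B=0$ and $B'=(n,y)$, with $y\in\Z^2$ and $|y|_\infty\leq n\leq M/2$. Consider those functions
\begin{equation*}
\psi_{i,r}(t)=(1-|2^{-i}t-r|)_+,\qquad i\geq0,\ r\in\Z,
\end{equation*}
that are supported in $[0,n]$. Let $\zeta_{i,r}$ be independent and uniform in $[-1,1]^2$, and set
\begin{equation*}
X(t)=\frac1{16}\sum_{i,r}2^{3i/4}\psi_{i,r}(t)\,\zeta_{i,r},\qquad\gamma_t=\big(t,\lfloor ty/n+X(t)\rfloor\big),\quad t=0,\dots,n.
\end{equation*}
The function $X$ vanishes at $0$ and $n$. Its Lipschitz constant in the maximum norm is at most $\frac18\sum_i2^{-i/4}<1$. So $\gamma$ runs from $B$ to $B'$ through adjacent boxes, and its first coordinate increases at each step. Two copies can only meet at equal values of $t$. Since $|X(t)-X'(t)|_\infty\leq n\leq M/2$, a meeting on the torus is a meeting in $\Z^3$, and it implies $|X(t)-X'(t)|_\infty<1$.

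Let $0=t_0<t_1<\dots<t_k<n$ be integers and put $d_l=\min\{t_l-t_{l-1},n-t_l\}$. If $d_l\geq2$, choose $i$ and $r$ with $2^{i+1}\leq d_l<2^{i+2}$ and $|t_l-2^ir|\leq2^{i-1}$. Then $\psi_{i,r}$ is supported in $(t_{l-1},n)$, and $\psi_{i,r}(t_l)\geq1/2$. Given all other variables, the integration over $\zeta_{i,r}$ shows that a meeting at $t_l$ has probability at most $Cd_l^{-3/2}$. The meetings at $t_1,\dots,t_{l-1}$ do not depend on this variable. For $d_l=1$ the bound is trivial.

Integrating in the order $l=k,\dots,1$, we find that the probability of meeting at all of $t_1,\dots,t_k$ is at most $\prod_lCd_l^{-3/2}$. The sum of $d_l^{-3/2}$ over $t_l$ is bounded uniformly in $t_{l-1}$ and $n$. Hence $\mathbf E\binom{I-2}{k}\leq C^k$ for all $k$, and
\begin{equation*}
\mathbf E(1+\eps)^I\leq\frac{(1+\eps)^2}{1-C\eps}\qquad\text{for }\eps<1/C. \qedhere
\end{equation*}
\end{proof}

\end{document}
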